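\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grdim}{grdim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\tJ}{\widetilde{\mathcal{J}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fS}{\mathfrak{S}}

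\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Categorified Young symmetrizers and Nichols algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A parabolic subgroup $W_I$ of a finite Coxeter group determines an idempotent complex $\bP_I$ of singular Soergel bimodules. In type $\mathbb{A}$ these complexes categorify Young symmetrizers of all shapes. We show that every $\bP_I$ is governed by a finite Hopf algebra in the Drinfeld center of Lusztig's fusion category, whose Euler characteristic is given by generic degrees. When the fusion category is trivial, we deduce that $H^\bullet\End(\bP_I)$ is a polynomial ring. This covers the one-row symmetrizer of every finite Coxeter group and every shape in type $\mathbb{A}$. We then identify the Hopf algebra, and with it $H^\bullet\End(\bP_I)$, for the cuspidal cells of all Weyl groups other than $\mathbb{E}_7$. In types $\mathbb{B}$ and $\mathbb{D}$ it is the positive part of a small quantum group. In types $\mathbb{G}_2$, $\mathbb{F}_4$ and $\mathbb{E}_8$ it is, up to a cocycle twist, the Fomin--Kirillov algebra of dimension $12$, $576$ and $8294400$ respectively.
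\end{abstract}

\section{Introduction}

Categorified Young symmetrizers are idempotent complexes of Soergel bimodules. In type $\mathbb{A}$ they diagonalize the full twist~\cite{EH}, and their endomorphism rings were conjectured in~\cite{GNR} to be rings of functions on charts of flag Hilbert schemes. These rings were computed for one row by Hogancamp~\cite{Hog18}, for one column by Abel and Hogancamp~\cite{AH}, and for the one-row symmetrizer of type $\mathbb{B}$ by \c{C}ataltepe~\cite{Cat}. The one-row computations rest on a two-term recursion in the rank, and in both types the answer is a polynomial ring.

We study a symmetrizer $\bP_I$ for each finite Coxeter system $(W,S)$ and each $I\subset S$. For $I=\emptyset$ it is the one-row symmetrizer. If $W=\fS_n$ and $W_I$ is the column group of a partition $\lambda$, it is a symmetrizer of shape $\lambda$, analogous to the clasps of~\cite{Cau}. In place of a recursion, we use a Hopf algebra. Let $\cJ$ be Lusztig's fusion category for the left cell of the longest element of $W_I$. In Section~\ref{sec:hopf} we construct a finite bigraded Hopf algebra $\fN_I$ in the Drinfeld center of $\cJ$, together with a multiplicative spectral sequence
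\[
\Ext_{\fN_I}(\one,\one)\ \Longrightarrow\ H^\bullet\End(\bP_I).
\]
If $\cJ$ is trivial, the classical structure theory of Hopf algebras forces $H^\bullet\End(\bP_I)$ to be a polynomial ring. This is Theorem~\ref{thm:poly}. It extends the ring computations of~\cite{Hog18,Cat} to all finite Coxeter groups, and to all partitions in type $\mathbb{A}$.

When $\cJ$ is not trivial, polynomiality can fail, and it already fails in type $\mathbb{B}_2$. Our main result, Theorem~\ref{thm:cusp}, shows what replaces it for the cuspidal cells, which are those whose families cannot be obtained by induction. In type $\mathbb{B}_{k^2+k}$, the algebra $\fN_I$ is the Nichols algebra of Cartan type $\mathbb{A}_{2k}$ with parameter $-1$. In types $\mathbb{G}_2$, $\mathbb{F}_4$ and $\mathbb{E}_8$ it is the Nichols algebra $\fF_n$ of the transpositions in $\fS_n$, for $n=3,4,5$. These are cocycle twists of the three Fomin--Kirillov algebras known to be finite dimensional~\cite{FK,Ven}. For instance, for $\mathbb{A}_4\times\mathbb{A}_3\subset\mathbb{E}_8$ we obtain
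\[
H^\bullet\End(\bP_I)\cong\Ext_{\fF_5}(\C,\C)^{\fS_5},
\]
and the corresponding cell quotient of the Hecke category is the derived category of graded $\fF_5\rtimes\fS_5$-modules. As a consequence, the graded character of $\fF_5$ is given by generic degrees of $\mathbb{E}_8$.

The numerical coincidence between the Hilbert series of the Fomin--Kirillov algebras and unipotent degrees of $\mathbb{G}_2$, $\mathbb{F}_4$ and $\mathbb{E}_8$ has been noticed before; we believe the observation is Lusztig's. Theorem~\ref{thm:cusp} explains it. The closest earlier work we know is that of Chang~\cite{Chang}, who relates the cohomology of $\fF_n$ to Igusa zeta functions of the prehomogeneous spaces attached to the same three groups. The cohomology ring for $n=3$ was found by \c{S}tefan and Vay~\cite{SV}.

Our argument proves that $\fF_5$ is finite dimensional without any computation in that algebra. To show that it is all of $\fN_I$, we use its known Hilbert series.

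\section{Preliminaries}

We work over $\C$. Let $(W,S)$ be a finite Coxeter system and $\mathfrak{h}$ its geometric realization. For $\fS_n$ we also allow the permutation realization. Put $r=\dim\mathfrak{h}$ and $R=\operatorname{Sym}\mathfrak{h}^*$, and let $d_1,\dots,d_r$ be the degrees of the basic invariants. Fix $I\subset S$, let $w_I$ be the longest element of $W_I$, and put
\[
a=\ell(w_I),\qquad R^I=R^{W_I}.
\]

\subsection{Grading conventions}
We follow~\cite{Cat}. The cohomological shift is $T$ and the internal shift is $Q$. We set $q=Q^2$ and $t=T^2Q^{-2}$, and $\mathfrak{h}^*$ has degree $q$. The symbol $\Hom$ includes morphisms of all degrees. The Rouquier complex of the positive lift of $w\in W$ is $F(w)$, with $F(s)=(B_s\to t^{1/2}\one)$.

\subsection{Singular Soergel bimodules}
Let $\mathbf{H}$ be the Hecke algebra over $\C(Q)$, with Kazhdan--Lusztig basis $b_w$. We match its simple modules with irreducible representations $E$ of $W$ by the specialization $Q\mapsto1$, $b_s\mapsto 1-s$. Write the generic degree of $E$ as
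\[
D_E=f_E^{-1}q^{a_E}\,\overline{D}_E(q),\qquad \overline{D}_E(0)=1.
\]

Let $\cS$ be the monoidal category of singular Soergel $(R^I,R^I)$-bimodules, with unit $\one=R^I$. We write its tensor product as juxtaposition. The following facts come from~\cite{Wil} and Soergel's conjecture~\cite{EW}.
\begin{enumerate}[label=(S\arabic*)]
\item Up to shift, the indecomposable objects are the $B_p$, where $p$ is longest in $W_IpW_I$, and $B_{w_I}=\one$. The Soergel bimodule $R\otimes_{R^I}B_p\otimes_{R^I}R$ has class $Q^ab_p$. Write $b_{w_I}^2=\varpi b_{w_I}$ and $e=b_{w_I}/\varpi$. Then $[B_p]\mapsto b_p/\varpi$ identifies $K_0(\cS)\otimes\C(Q)$ with $e\mathbf{H}e$.
\item The graded dimension of $\Hom(B_p,B_{p'})$ is symmetric in $p,p'$ and lies in $\delta_{pp'}+Q\mathbb{N}[[Q]]$. Expanding the standard trace of $\mathbf{H}$ in characters, the Hom formula also gives
\begin{equation}\label{eq:hom}
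\grdim\Hom(\one,B)=\frac{q^{-a}}{\prod_i(1-q^{d_i})}\sum_E D_E\,\tr([B],eE).
\end{equation}
\item The rings $R^J$, for $J\subset S$, are Frobenius algebras over $R^W$ by means of Demazure operators. This makes singular Soergel bimodules pivotal. In $\cS$ we have $B_p^*\cong B_{p^{-1}}$.
\end{enumerate}

\subsection{The leading cell}
We use the standard properties of Lusztig's function $\mathbf{a}$, see~\cite{Lus03}. Every $p$ in (S1) has $\mathbf{a}(p)\geq a$.

\begin{definition}
We call $B_p$ \textbf{leading} if $\mathbf{a}(p)=a$. A bimodule is \textbf{lower} if it is a sum of shifts of $B_p$ with $\mathbf{a}(p)>a$.
\end{definition}

\noindent Lower bimodules form a two-sided tensor ideal which is closed under duals. Let $\overline{\cS}$ be the quotient of $\cS$ by the morphisms that factor through them.

If $B_{p''}$ is leading, the coefficient of $b_{p''}$ in $b_pb_{p'}$ is bar invariant, has degree at most $a$, and is divisible by $\varpi$, which has degree $a$. So it is a constant multiple of $\varpi$. Thus in $\overline{\cS}$ a product of leading bimodules is a sum of \emph{unshifted} leading bimodules. These sums, with their degree zero morphisms, form a fusion category $\cJ$. It is the truncated convolution category of $\Gamma\cap\Gamma^{-1}$ from~\cite{Lus97}, where $\Gamma$ is the left cell of $w_I$. The simple modules of $K_0(\cJ)\otimes\C$ are the spaces $eE$ for $E$ in
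\[
\cX=\{E\subset\operatorname{Ind}_{W_I}^W(\operatorname{sgn})\ :\ a_E=a\},
\]
which is the set of constituents of the left cell representation.

Since no shifts occur, the morphisms of positive degree between leading bimodules form a tensor ideal in $\overline{\cS}$. Killing them and taking cohomology gives a monoidal functor
\[
\pi:\cK^b(\cS)\to\tJ,
\]
where $\tJ$ is the category of finite sums of objects $T^kQ^lX$ with $X\in\cJ$. On a minimal complex, $\pi$ simply lists the leading summands.

\subsection{Unital idempotents in $\Ch^-(\cS)$}
We recall a construction from~\cite{Hog20}. Let $B$ be the sum of the lower $B_p$. The algebra $\End(B)$ is Noetherian and nonnegatively graded. A minimal projective resolution of its module $\Hom(B,\one)$ has the form $\Hom(B,C)$, for a bounded-above complex $C$ of lower bimodules with a map $C\to\one$.

\begin{definition}
The \textbf{categorified Young symmetrizer} of $I$ is $\bP_I=\Cone(C\to\one)$.
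\end{definition}

\noindent By construction $\Hom(B',\bP_I)$ is acyclic for every lower $B'$. Hence $\Hom(B,\bP_IB')\cong\Hom(BB'^*,\bP_I)$ is acyclic. As $\bP_IB'$ is a bounded-above complex of lower bimodules, it is contractible. The same holds for $B'\bP_I$. So $\bP_I$ is a unital idempotent, and $\bP_\emptyset$ is the complex studied in~\cite{Hog18,Cat}.

By the general theory~\cite{Hog17}, $\End(\bP_I)\simeq\Hom(\one,\bP_I)$ has graded commutative cohomology. For bounded $X$ and $Y$, the space $H^\bullet\Hom(X,\bP_IY)$ is the space of morphisms in the Verdier quotient of $\cK^b(\cS)$ by complexes of lower bimodules. Its $Q$-degrees are bounded below, since only nonnegative powers of $Q$ occur in $\bP_I$.

\subsection{Nichols algebras}
For a finite group $\cG$, an object of the Drinfeld center of $\Rep\cG$ is a Yetter--Drinfeld module $V=\bigoplus_{g\in\cG}V_g$. Each conjugacy class $c$ gives a simple one, the permutation module $\C[c]$. These are the only simple ones with a nonzero $\cG$-invariant.

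We always regard $V$ as \emph{odd}, so its braiding is $v\otimes v'\mapsto-gv'\otimes v$ for $v\in V_g$. The \textbf{Nichols algebra} $\fB(V)$ is the smallest graded braided Hopf algebra quotient of the tensor algebra that contains $V$. We need the following examples, where $[k]_z=1+z+\dots+z^{k-1}$.
\begin{enumerate}[label=(N\arabic*)]
\item Suppose that $V$ has a basis with braiding $v_i\otimes v_j\mapsto q_{ij}v_j\otimes v_i$, where $q_{ij}=\pm1$. Join $i\neq j$ by an edge when $q_{ij}q_{ji}=-1$. Then $\fB(V)$ is finite dimensional if and only if all $q_{ii}=-1$ and the graph is a union of ADE diagrams. In that case its Hilbert series is $\prod_{\alpha>0}(1+z^{\operatorname{ht}\alpha})$~\cite{Hec}. We write $\mathfrak{u}_m$ for such an algebra with graph $\mathbb{A}_m$.
\item Let $\fF_n=\fB(\C[c])$, where $c$ is the class of transpositions in $\fS_n$. For $n=3,4,5$ the Hilbert series are
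\[
[2]_z^2[3]_z,\qquad [2]_z^2[3]_z^2[4]_z^2,\qquad [4]_z^4[5]_z^2[6]_z^4,
\]
of degrees $4$, $12$ and $40$. See~\cite{FK,MS,GHV}. The last was found by machine.
\item Let $\fF_3'=\fB(\C[c]\oplus\rho)$ for $\cG=\fS_3$, where $\rho$ is the two-dimensional irreducible representation, placed in degree $1\in\fS_3$. By~\cite{HV}, it has dimension $2304$ and Hilbert series $[2]_z^4[3]_z[2]_{z^2}^2[3]_{z^2}[2]_{z^3}^2$, of degree $20$.
\end{enumerate}

A finite-dimensional connected graded Hopf algebra in this setting is a Frobenius algebra. So its top degree part is one dimensional and lies in every nonzero graded ideal. The next criterion goes back to Andruskiewitsch and Gra\~{n}a~\cite{AG}.

\begin{lemma}\label{lem:top}
Let $\fN$ be such a Hopf algebra, with top degree $2N$. Let $V\subset\fN$ be an odd Yetter--Drinfeld submodule of primitive elements of degree $2$. Then $\fB(V)$ is finite dimensional, and its Hilbert series has degree at most $N$. If the degree is $N$, then $\fN\cong\fB(V)$.
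\end{lemma}
\begin{proof}
The subalgebra $\fN'$ generated by $V$ is a graded Hopf subalgebra, and it maps onto $\fB(V)$. This gives the bound. In the case of equality, the surjections $\fN'\to\fB(V)$ and $\fN^*\to\fN'^*$ are nonzero in top degree. Their kernels therefore vanish.
\end{proof}

\section{Hopf algebras for categorified Young symmetrizers}\label{sec:hopf}

We first produce bounded complexes which play the role of the finite projectors in~\cite{Hog18,Cat}.

\begin{lemma}\label{lem:adjoint}
The functor $\pi$ has a left adjoint $\pi^L$ and a right adjoint $\pi^R$. For $B_p$ leading, $\bK_p:=\pi^L(B_p)$ is a bounded minimal complex
\[
B_p\to K^1\to K^2\to\cdots
\]
in which $K^k$ is a sum of bimodules $Q^{-l}B_{p'}$ with $l\geq k$.
\end{lemma}

\noindent Write $\bK=\pi^L(\one)$, and define
\[
\fN_I:=\pi(\bK)=\bigoplus_{k,l}T^kQ^{-l}\,\fN^{k,l},\qquad \fN^{k,l}\in\cJ.
\]
We call $l$ the \textbf{weight}. The sum is finite, and its part of weight zero is $\one$.

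\begin{thm}\label{thm:hopf}
Let $W$ be any finite Coxeter group and $I\subset S$.
\begin{enumerate}[label=(\arabic*)]
\item $\fN_I$ is a bigraded Hopf algebra in the Drinfeld center of $\cJ$, with the Koszul sign rule for the degree $k$.
\item The element $\chi=\sum_{k,l}(-1)^kQ^l[\fN^{k,l}]^*$ acts on $eE$, for each $E\in\cX$, by the scalar
\[
\chi_E=\prod_{i=1}^r(1-q^{d_i})\Big/\,\overline{D}_E(q).
\]
\end{enumerate}
\end{thm}

\noindent The symmetrizer is recovered from $\fN_I$ by Koszul duality. Let $\cE$ be the $dg$-algebra $\End(\bigoplus_p\bK_p)$, where $B_p$ runs over the leading bimodules, and let $\Pi=\Hom(\bigoplus_p\bK_p,-)$.

\begin{proposition}\label{prop:koszul}
Finite-dimensional bigraded $H^\bullet\cE$-modules are the same as $\fN_I$-modules in $\tJ$. For bounded complexes $X$ and $Y$, the functor $\Pi$ induces an isomorphism
\[
H^\bullet\Hom(X,\bP_IY)\cong\Ext_{\cE}(\Pi X,\Pi Y).
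\]
In particular, there is a convergent multiplicative spectral sequence
\[
\Ext_{\fN_I}(\one,\one)\Longrightarrow H^\bullet\End(\bP_I).
\]
\end{proposition}

\noindent Here $\Ext_{\fN_I}$ is taken in $\tJ$, with Koszul signs. A class in $\Ext^s$ of internal bidegree $(k,l)$ contributes in degree $T^{s-k}Q^l$.

\subsection{Existence of the finite projectors}
\begin{proof}[Proof of Lemma~\ref{lem:adjoint}]
Let $A=\End(\bigoplus_pB_p)$, with $p$ running over all the elements in (S1). It is Noetherian, and $\cK^b(\cS)$ is its category of perfect complexes. We view graded $A$-modules as functors on $\cS$. We claim that every finite-dimensional module $M$ has a finite projective resolution. By duality it suffices to treat contravariant functors.

Suppose first that $I=\emptyset$, and put $F'(w)=F(w^{-1})^{-1}$. For each $w$, the families $\{F(y)\}$, $\{F'(y)\}$ and $\{B_y\}$ with $y\leq w$ generate the same triangulated subcategory. By~\cite{LW}, $H^\bullet\Hom(F(w),F'(y))$ is $R$ if $w=y$ and zero otherwise. So the $F'(w)$ give a semiorthogonal decomposition of the derived category of $A$, whose pieces are copies of the derived category of $R$. Applying $\Hom(F(w),-)$ finds the components of $M$. It shows that $M$ is an iterated extension of the objects
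\begin{equation}\label{eq:layers}
\Hom(F(w),M)\otimes^L_RF'(w),\qquad w\in W.
\end{equation}
These are perfect, because $R$ has finite global dimension.

For general $I$, let $\operatorname{res}$ and $\operatorname{ind}$ be restriction and induction between ordinary Soergel bimodules and $\cS$. They are biadjoint up to shift. Take a finite resolution of $M\circ\operatorname{res}$ by representable functors, and precompose it with $\operatorname{ind}$. This gives a finite resolution of $M\circ\operatorname{res}\circ\operatorname{ind}$ by representable functors. Since $R$ is free over $R^I$, the functor $\operatorname{res}\circ\operatorname{ind}$ is a sum of shifts of the identity. The claim follows.

Now let $L_p$ be the simple covariant functor sending a bimodule to the multiplicity space of $B_p$ in it. Its minimal resolution is $\Hom(\bK_p,-)$ for a bounded complex $\bK_p$, which has the stated form by (S2). For any bounded complex $Y$, the space $H^\bullet\Hom(\bK_p,Y)=H^\bullet(L_pY)$ is the multiplicity space of $B_p$ in $\pi Y$. This gives $\pi^L$. The right adjoint is $\pi^R(X)=\pi^L(X^*)^*$.
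\end{proof}

\subsection{The Hopf algebra structure}
We use two theorems on Hopf monads. If a monoidal functor $\pi$ between rigid categories has a left adjoint, then $\mathsf{T}=\pi\pi^L$ is a Hopf monad~\cite{BV}. If a Hopf monad $\mathsf{T}$ has an augmentation, meaning a morphism of Hopf monads $\mathsf{T}\to\id$, then $\mathsf{T}\one$ is a Hopf algebra in the Drinfeld center, and $\mathsf{T}\cong\mathsf{T}\one\otimes-$~\cite[Section 5]{BLV}. The half-braiding is the composite of the isomorphisms
\begin{equation}\label{eq:half}
\mathsf{T}\one\otimes X\longleftarrow\mathsf{T}X\longrightarrow X\otimes\mathsf{T}\one
\end{equation}
obtained from the comultiplication and the augmentation.

\begin{proof}[Proof of Theorem~\ref{thm:hopf}(1)]
By Lemma~\ref{lem:adjoint}, we have $\mathsf{T}=\bigoplus_{l\geq0}\mathsf{T}_l$, where $\mathsf{T}_l$ lowers the $Q$-degree by $l$. The unit identifies $\id$ with $\mathsf{T}_0$. All structure maps preserve the $Q$-degree, so projection onto $\mathsf{T}_0$ is an augmentation. Hence $\fN_I=\mathsf{T}\one$ is a Hopf algebra in the center of $\tJ$.

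Let $B$ be a shift of a leading bimodule. For degree reasons, $\pi$ sends the counit $\pi^L\pi B\to B$ to the augmentation. So~\eqref{eq:half}, for $X=\pi B$, is the image under $\pi$ of the projection formula isomorphisms $\bK B\leftarrow\pi^L\pi B\to B\bK$. The degree zero endomorphisms of $\pi^L\pi B$ are scalars. Therefore:
\begin{itemize}
\item[$(*)$] the half-braiding with $\pi B$ is induced by the unique homotopy class of maps $\bK B\to B\bK$ which is the identity on the initial term $B$.
\end{itemize}
When $B$ is a shift of $\one$, this map is the Koszul sign. So $\fN_I$ is a bigraded Hopf algebra in the center of $\cJ$ with the stated sign rule.
\end{proof}

\subsection{The Euler characteristic}
\begin{proof}[Proof of Theorem~\ref{thm:hopf}(2)]
Let $\kappa\in e\mathbf{H}e$ be the class of $\pi^R(\one)=\bK^*$, so that $\pi(\kappa)=\chi$. Taking the coefficient of $[\one]$ is a trace on the semisimple algebra $K_0(\cJ)\otimes\C$. So it has the form $\sum_{E\in\cX}c_E\tr(-,eE)$ for constants $c_E$. Put $c_E=0$ for $E\notin\cX$.

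For $B\in\cS$, adjunction gives
\[
H^\bullet\Hom(\one,\pi^R(\one)B)\cong H^\bullet\Hom(B^*,\pi^R\one)\cong\Hom(\one,\pi B).
\]
Take Euler characteristics and apply~\eqref{eq:hom}. For all $h\in e\mathbf{H}e$, we get
\[
\sum_E\frac{q^{-a}D_E}{\prod_i(1-q^{d_i})}\tr(\kappa h,eE)=\sum_Ec_E\tr(h,eE).
\]
Since $e\mathbf{H}e$ is split semisimple, $\kappa$ acts on $eE$ by the scalar $c_Ef_E\chi_E$ for $E\in\cX$. The constant term of $\chi$ is $[\one]$, so $c_Ef_E=1$.
\end{proof}

\noindent We record that the coefficient of $[\one]$ in any $h\in K_0(\cJ)$ is
\begin{equation}\label{eq:unit}
\sum_{E\in\cX}f_E^{-1}\tr(h,eE).
\end{equation}

\subsection{Recovering $\bP_I$}
\begin{proof}[Proof of Proposition~\ref{prop:koszul}]
Morphisms between the objects $\pi^LX$ are the morphisms between free $\mathsf{T}$-modules. As $\tJ$ is semisimple, the free modules are projective generators. This proves the first statement.

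The functor $\Pi$ sends lower bimodules to acyclic complexes, so $\Pi Y\simeq\Pi(\bP_IY)$. For fixed $X$ we obtain a map
\[
\theta_Y:\Hom(X,\bP_IY)\to\operatorname{RHom}_\cE(\Pi X,\Pi Y),
\]
compatible with cones in $Y$.

Suppose first that $Y=\pi^R(B_p)$. The projection formula gives $BY\simeq0$ for lower $B$, so $\bP_IY\simeq Y$. Adjunction gives $H^\bullet\Hom(X,Y)\cong H^\bullet\Hom(\bK_p,X)^*$, naturally in $X$. In particular $H^\bullet\Pi Y$ is the dual of a projective $H^\bullet\cE$-module, so it is injective. Therefore
\[
\Ext_\cE(\Pi X,\Pi Y)=\Hom_{H^\bullet\cE}(H^\bullet\Pi X,H^\bullet\Pi Y)=H^\bullet\Hom(\bK_p,X)^*.
\]
Both identifications are given by composition followed by the same functional on $H^\bullet\Hom(\bK_p,Y)$. So $\theta_Y$ is a quasi-isomorphism.

For general $Y$, put $Y_0=Y$ and $Y_{m+1}=\Cone(Y_m\to\pi^R\pi Y_m)$. By the previous paragraph, the cones of the maps $\theta_{Y_m}$ agree up to powers of $T$. The map $\pi Y_m\to\pi\pi^R\pi Y_m$ is split injective, and it is an isomorphism in the lowest $Q$-degree. So the lowest $Q$-degree of $\pi Y_m$ tends to infinity with $m$.

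The same is then true of the cohomology of both sides of $\theta_{Y_m}$. For the source, take $Y_m$ minimal, and recall that $\bP_I$ kills its lower terms. For the target, $H^\bullet\cE$ lies in $Q$-degrees $\leq0$, so $\Pi X$ has a semiprojective resolution whose generators have $Q$-degree bounded above. It follows that $\Cone(\theta_Y)$ is acyclic.

For $X=Y=\one$, we conclude that $\Pi$ induces a ring isomorphism $H^\bullet\End(\bP_I)\cong\Ext_\cE(\Pi\one,\Pi\one)$. The spectral sequence is the Eilenberg--Moore spectral sequence. It converges because the reduced bar complex of $H^\bullet\cE$ is finite in each $Q$-degree.
\end{proof}

\begin{remark}
For $Y=\one$, the tower in this proof builds $\bP_I$ from infinitely many shifts of the bounded complexes $\pi^R(B_p)$. It is our substitute for the semi-infinite ladder of~\cite{Hog18,Cat}.
\end{remark}

\section{The ring structure of $H^\bullet\End(\bP_I)$}\label{sec:poly}

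\begin{thm}\label{thm:poly}
Suppose that the left cell representation of $w_I$ is an irreducible representation $E$. Then $H^\bullet\End(\bP_I)$ is a polynomial ring on $r$ generators of even cohomological degree. Their $Q$-degrees $l_1,\dots,l_r$ are determined by $\prod_i(1-Q^{l_i})=\chi_E$. In particular:
\begin{enumerate}[label=(\arabic*)]
\item For every finite Coxeter group,
\[
H^\bullet\End(\bP_\emptyset)\cong\C[u_1,\dots,u_r],\qquad\deg(u_i)=qt^{1-d_i}.
\]
\item Let $W=\fS_n$ act on $\C^n$, and let $W_I$ be the column group of a partition $\lambda$. Then there is one generator for each box of $\lambda$, and its $Q$-degree is twice the hook length of that box.
\end{enumerate}
\end{thm}

\begin{proof}
The hypothesis says that $\cJ$ is the category of vector spaces. So $\fN_I$ is an ordinary finite-dimensional connected Hopf superalgebra. Filter it by powers of its augmentation ideal. The associated graded Hopf algebra is generated by primitive elements, so it is the enveloping algebra of a Lie superalgebra~\cite{MM}. Being finite dimensional, it has no even primitives. It is therefore an exterior algebra, on generators of bidegrees $(k_i,l_i)$ with $k_i$ odd.

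By Theorem~\ref{thm:hopf}(2), $\prod_i(1-Q^{l_i})=\chi_E$. Since $D_E(1)=\dim E\neq0$, the right side vanishes to order exactly $r$ at $Q=1$. So there are $r$ generators.

The cohomology of this exterior algebra is polynomial, on classes of degrees $T^{1-k_i}Q^{l_i}$. These are all even. So the spectral sequence of the filtration degenerates, and then so does the one in Proposition~\ref{prop:koszul}. Thus $H^\bullet\End(\bP_I)$ is generated by $r$ even classes of these degrees, and has the Hilbert series of the polynomial ring on them. It is commutative, so it is that polynomial ring.

Statement (2) is now the hook formula for generic degrees. For (1), $E$ is trivial and $l_i=2d_i$. As $k_i$ is odd and $k_i\leq l_i$, we have $l_i-k_i\geq1$ for each $i$.

For the reverse inequality, apply~\eqref{eq:layers} to $M=\pi^R(\one)$. We have $\pi F(w)=t^{\ell(w)/2}\C$ and $\pi F'(w)=t^{-\ell(w)/2}\C$. So $\Hom(F(w),M)\simeq t^{-\ell(w)/2}\C$, which we resolve over $R$ by the Koszul complex. The Poincar\'e polynomial of $\pi M=\fN_I^*$ is therefore bounded, coefficient by coefficient, by
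\[
(1+T^{-1}Q^2)^r\sum_{w\in W}t^{-\ell(w)}.
\]
Every monomial $T^{-k}Q^l$ here has $l-k\leq r$. Applying this to the product of all the exterior generators gives $\sum_i(l_i-k_i)\leq r$. Hence $k_i=2d_i-1$, and $T^{1-k_i}Q^{l_i}=qt^{1-d_i}$.
\end{proof}

\noindent In type $\mathbb{B}_n$, statement (1) gives the degrees $qt^{-1},qt^{-3},\dots,qt^{1-2n}$ found in~\cite{Cat}.

\section{Symmetrizers for cuspidal cells}\label{sec:cusp}

We now treat the pairs in the following table. In the first row $m\geq2$ and $n=m+(m-2)+\cdots$, the sum running over the positive terms.
\[
\begin{array}{c|c|c|c|c|c}
W & W_I & \cG & 2a+r & \fB & \dim\fB\\ \hline
\begin{array}{c}\mathbb{B}_n\ (m\text{ even})\\ \mathbb{D}_n\ (m\text{ odd})\end{array}
 & \fS_m\times\fS_{m-2}\times\cdots & (\Z/2)^{\lfloor m/2\rfloor} & \binom{m+2}{3} & \mathfrak{u}_m & 2^{m(m+1)/2}\\
\mathbb{G}_2 & \mathbb{A}_1 & \fS_3 & 4 & \fF_3 & 12\\
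\mathbb{F}_4 & \mathbb{A}_2\times\mathbb{A}_1 & \fS_4 & 12 & \fF_4 & 576\\
\mathbb{E}_6 & \mathbb{A}_2\times\mathbb{A}_2\times\mathbb{A}_1 & \fS_3 & 20 & \fF_3' & 2304\\
\mathbb{E}_8 & \mathbb{A}_4\times\mathbb{A}_3 & \fS_5 & 40 & \fF_5 & 8294400
\end{array}
\]

\begin{thm}\label{thm:cusp}
In each row of the table, there is a tensor equivalence $\cJ\simeq\Rep\cG$ under which $\fN_I\cong\fB$, with the generators of $\fB$ in bidegree $(1,2)$. There is an isomorphism of rings
\[
H^\bullet\End(\bP_I)\cong\Ext_{\fB}(\C,\C)^{\cG},
\]
under which a class in $\Ext^s$ of internal degree $j$ has degree $T^{s-j}q^j$. The Verdier quotient of $\cK^b(\cS)$ by complexes of lower bimodules is equivalent, as a triangulated category, to the bounded derived category of finite-dimensional weight-graded $\fB\rtimes\cG$-modules.
\end{thm}

\noindent Once $\cJ\simeq\Rep\cG$ is fixed, $\cX$ is in bijection with the conjugacy classes of $\cG$. We write $E_g$ for the member of $\cX$ such that each $[X]$ acts on $eE_g$ by $\tr(g,X)$. By~\eqref{eq:unit}, $f_{E_g}$ is the order of the centralizer of $g$. Theorems~\ref{thm:hopf} and~\ref{thm:cusp} together give the following.

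\begin{corollary}
For $g\in\cG$ we have $\sum_j(-q)^j\tr(g,\fB_j)=\prod_i(1-q^{d_i})\big/\overline{D}_{E_g}(q)$.
\end{corollary}

\noindent To prove the theorem, we locate the generators of $\fB$ in weight two, and then compare top degrees.

\subsection{Input from the theory of families}
Let $\upsilon(E)$ be the coefficient of $q$ in $\overline{D}_E$. Let $\mu(E)$ be the multiplicity of $E$ in the polynomials of degree $a+1$ on $\mathfrak{h}$. We use three known facts.
\begin{enumerate}[label=(L\arabic*)]
\item In each row, $\cX$ lies in the cuspidal family of $W$, whose group is $\cG$. This family is stable under tensoring with the sign representation, so $\overline{D}_E$ has degree $\ell(w_0)-2a$. Its special member is the only one that occurs in the polynomials of degree at most $a$. See~\cite[Chapters 4, 5 and 8]{Lus84}.
\item In this family, the generic degrees are obtained from the fake degrees by Lusztig's Fourier matrix $\{\,,\}$~\cite[Chapter 4]{Lus84}. In particular,
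\[
\upsilon(E)=f_E\sum_{E'}\{E,E'\}\,\mu(E').
\]
\item For these cells, $\cJ$ is the category of $\cG$-equivariant vector bundles on $\cG/H\times\cG/H$, where $H$ is the subgroup attached to the left cell in~\cite{Lus87}. This is the theorem of Bezrukavnikov, Finkelberg and Ostrik~\cite{BFO}. So $\cJ\simeq\Rep\cG$ if $H=\cG$, and also if $\cG$ is an elementary abelian $2$-group.
\end{enumerate}

Suppose that $\cJ\simeq\Rep\cG$. The top weight part of $\fN_I$ is then one dimensional, so it cannot cancel in the Euler characteristic. Since $\sum_id_i=\ell(w_0)+r$, Theorem~\ref{thm:hopf}(2) and (L1) show that
\begin{equation}\label{eq:topweight}
\text{the top weight of $\fN_I$ is }2(2a+r).
\end{equation}

\subsection{The part of weight two}
\begin{lemma}\label{lem:two}
Suppose that $\cJ\simeq\Rep\cG$ for one of the groups in the table. Suppose that $\upsilon$ attains its maximum on $\cX$ only at the special representation, and that
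\begin{equation}\label{eq:average}
\sum_{E\in\cX}f_E^{-1}\upsilon(E)=|S\setminus I|.
\end{equation}
Then the part of $\fN_I$ of weight two is $V:=\fN^{1,2}$, and it consists of primitive elements. Moreover:
\begin{enumerate}[label=(\arabic*)]
\item $\tr(g,V)=\upsilon(E_g)$ for all $g\in\cG$.
\item If $c$ is the class of $g$, then $\C[c]$ occurs in $V$ with multiplicity $\mu(E_g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every element of $\cG$ is conjugate to its inverse, so we may ignore duals. Let $R^I_2$ be the space of invariant linear forms, which has dimension $|S\setminus I|$. For every $p$, leading or not, let $\nu_p$ be the dimension of the degree one part of $\Hom(\one,B_p)$. Then $Q^{-1}B_p$ occurs $\nu_p$ times in $K^1$. The complex $\Hom(\bK,\one)$ is exact in $Q$-degree two, so by (S2)
\[
[\fN^{2,2}:\one]-\Big([\fN^{1,2}:\one]+\sum_p\nu_p^2\Big)+\dim R^I_2=0.
\]
All $d_i\geq2$, so $\chi_E=1-\upsilon(E)q+\cdots$. By~\eqref{eq:unit} and~\eqref{eq:average}, we get $[\fN^{1,2}:\one]-[\fN^{2,2}:\one]=\dim R^I_2$. Hence every $\nu_p$ is zero.

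It follows that $K^k$ has only terms of weight at least $k+1$, for $k\geq1$. So $\fN_I$ vanishes in weight one and equals $V$ in weight two. Thus $V$ is primitive, and (1) holds. By the hypothesis on the maximum, $E_1$ is the special representation.

To prove (2), we compute one operator in two ways. For a singular Soergel bimodule $X$, let $\tau_X(f)$ be the polynomial obtained by drawing a closed loop labelled $X$ around a polynomial $f$. In other words, it is the right partial trace of $\id_X\otimes f$. The operator $\tau_X$ is additive and multiplicative in $X$, and does not see shifts.

\emph{First computation.} Let $\delta_J$ be the product of the positive roots of $W_J$. The loops for restriction and induction along $R^J\subset R$ are the Demazure operator $\partial_J$ and multiplication by $\delta_J$. So $\tau_{B_s}=\alpha_s\partial_s=1-s$, and an ordinary Soergel bimodule acts on $R$ through its class in $\C[W]$. For $X\in\cS$, the loop for $R\otimes_{R^I}X\otimes_{R^I}R$ is $\delta_I\tau_X\partial_I$. By (S1) its class in $\C[W]$ is $|W_I|\,[X]$. For $f\in R^I$ we have $\partial_I(\delta_If)=|W_I|f$, and so
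\[
\delta_I\,\tau_X(f)=[X]\cdot(\delta_If).
\]
Thus multiplication by $\delta_I$ identifies $R^I$ with $eR$ as a module over $e\C[W]e$. In particular, $1\in R^I$ affords the special representation, and $eE_g$ occurs in $R^I_2$ with multiplicity $\mu(E_g)$. The first fact gives $\tau_X(1)=\dim X$ for $X\in\cJ$. So the pivotal structure of $\cJ$ is the standard one on $\Rep\cG$.

\emph{Second computation.} Work in $\overline{\cS}$. Let $d:\one\to Q^{-2}V$ be the corresponding component of the first differential of $\bK$. Since all $\nu_p$ vanish, no nonzero element of $R^I_2$ factors through a lower bimodule, and $\xi\mapsto\xi\circ d$ is an isomorphism $\Hom_\cJ(V,\one)\to R^I_2$.

Let $\sigma_X:VX\to XV$ be the half-braiding. The map in $(*)$ commutes with the first differential, and there are no morphisms of negative degree. Hence $\sigma_X\circ(d\otimes\id_X)=\id_X\otimes d$, and so
\[
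\id_X\otimes(\xi\circ d)=(\id_X\otimes\xi)\circ\sigma_X\circ(d\otimes\id_X).
\]
Suppose that $\xi$ is supported on the class of $g$. On $V_g\otimes X$, the map $\sigma_X$ is the flip followed by the action of $g$ on $X$. Taking the partial trace over $X$ gives
\[
\tau_X(\xi\circ d)=\tr(g,X)\,\xi\circ d.
\]
So the multiplicity of $eE_g$ in $R^I_2$ is the dimension of the space of invariant functionals on $V$ supported on $c$. This is the multiplicity of $\C[c]$ in $V$.
\end{proof}

\subsection{Types $\mathbb{B}$ and $\mathbb{D}$}
We use symbols as in~\cite[4.5--4.6]{Lus84}. The cuspidal family consists of the symbols with entries $0,1,\dots,m$, of which $\lfloor m/2\rfloor+1$ are in the first row. The special symbol has first row $\{m,m-2,\dots\}$. Label a symbol by the set $M$ of entries which are in a different row than in the special one, and call the representation $E(M)$. In type $\mathbb{D}$, complementary sets give the same representation. We have
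\[
f_{E(M)}=|\cG|,\qquad\{E(M),E(M')\}=|\cG|^{-1}(-1)^{|M\cap M'|}.
\]
Put $\varepsilon_i=\{i-1,i\}$ for $1\leq i\leq m$.

A bipartition $(\alpha;\beta)$ occurs in $R$ with graded multiplicity $q^b(1+O(q^2))$, where $b=\sum_j\big(\alpha_j'(\alpha_j'-1)+\beta_j'^2\big)$. For our symbols this reads $b=a+\sum_{s=1}^m\binom{y_s}{2}$, where $y_s$ is the number of entries $\geq s$ in the first row minus the number in the second. So $b=a+1$ exactly when $M$ is one of the $\varepsilon_i$. By (L2),
\begin{equation}\label{eq:upsilon}
\upsilon(E(M))=\sum_{i=1}^m(-1)^{|M\cap\varepsilon_i|}.
\end{equation}

By the Pieri rule, $\operatorname{Ind}_{W_I}^W(\operatorname{sgn})$ contains each bipartition obtained by giving every factor $\fS_j$ of $W_I$ one column of $\alpha$ and one column of $\beta$, of total length $j$. The lengths $(\lceil j/2\rceil;\lfloor j/2\rfloor)$ give the special symbol. For a factor $\fS_j$ we may instead use $(j/2+1;j/2-1)$ if $j$ is even, or $(\lfloor j/2\rfloor;\lceil j/2\rceil)$ if $j$ is odd. This changes $M$ by $\varepsilon_{m-j+1}$. So $\cX$ contains $E(M)$ whenever $M$ is a union of sets $\varepsilon_i$ with $i$ odd. These are $|\cG|$ representations, so by (L3) they are all of $\cX$.

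The average of~\eqref{eq:upsilon} over $\cX$ is the number of odd $i$, which is $\lceil m/2\rceil=|S\setminus I|$. The maximum value $m$ occurs only at the special representation. So Lemma~\ref{lem:two} applies, and $V$ is a sum of $m$ one-dimensional Yetter--Drinfeld modules. Consider their graph, as in (N1).

By part (2) of the lemma, for each odd $i$ one of these lines has trivial action and has a degree $g_i$ with $E_{g_i}=E(\varepsilon_i)$. This line is joined to exactly those lines on which $g_i$ acts by $-1$. By part (1) and~\eqref{eq:upsilon}, their number is the number of neighbors of $i$ in the path $1,2,\dots,m$. Summing over odd $i$ gives $m-1$ distinct edges.

By Lemma~\ref{lem:top}, $\fB(V)$ is finite dimensional, so the graph is a union of ADE diagrams. A forest with $m$ vertices and at least $m-1$ edges is connected. If $h$ is its Coxeter number, then the top degree of $\fB(V)$ is
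\[
\sum_{\alpha>0}\operatorname{ht}\alpha=\frac{mh(h+1)}{6}\geq\binom{m+2}{3},
\]
with equality only in type $\mathbb{A}_m$. On the other hand, $2a+r=m^2+(m-2)^2+\dots=\binom{m+2}{3}$. Lemma~\ref{lem:top} and~\eqref{eq:topweight} now show that the graph is $\mathbb{A}_m$, and that $\fN_I\cong\mathfrak{u}_m$.

\subsection{Types $\mathbb{G}_2$, $\mathbb{F}_4$, $\mathbb{E}_6$ and $\mathbb{E}_8$}
Up to an automorphism of the Coxeter diagram, $I$ is the set of zeros of the weighted Dynkin diagram of the nilpotent orbit $G_2(a_1)$, $F_4(a_3)$, $D_4(a_1)$ or $E_8(a_7)$. In the tables of~\cite{Lus84,Lus87}, $\cX$ consists of the representations with labels $(x,1)$, one for each conjugacy class of $\cG$, and $H=\cG$. Omitting primes, they are
\begin{align*}
\mathbb{G}_2&:\ \phi_{2,1},\ \phi_{2,2},\ \phi_{1,3};\\
\mathbb{F}_4&:\ \phi_{12,4},\ \phi_{16,5},\ \phi_{9,6},\ \phi_{6,6},\ \phi_{4,7};\\
\mathbb{E}_6&:\ \phi_{80,7},\ \phi_{60,8},\ \phi_{10,9};\\
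\mathbb{E}_8&:\ \phi_{4480,16},\ \phi_{7168,17},\ \phi_{3150,18},\ \phi_{4200,18},\ \phi_{1344,19},\ \phi_{2016,19},\ \phi_{420,20}.
\end{align*}
The second entry $E'$ of each list is labelled by a transposition, and $\mu(E')=1$. In type $\mathbb{E}_6$ we also have $\mu(\phi_{90,8})=1$, where $\phi_{90,8}$ has label $(1,\rho)$. All other members of these families have $\mu=0$.

By (L2), the value of $\upsilon$ at the label $(x,1)$ is the number of transpositions commuting with $x$, plus $\tr(x,\rho)$ in type $\mathbb{E}_6$. This is the character of a faithful representation of $\cG$ with a one-dimensional space of invariants. Since $|S\setminus I|=1$, Lemma~\ref{lem:two} applies. So $V$ contains $\C[c]$, where $c$ is the class of an element $g$ with $E_g=E'$.

The centralizer of $g$ has order $f_{E'}$, the same as that of a transposition. In $\fS_3$ and $\fS_5$ this forces $g$ to be a transposition. In $\fS_4$ it could also be a $4$-cycle. However, a tensor autoequivalence of $\Rep\fS_4$ exchanges these two classes,\footnote{Modify the symmetry of $\Rep\fS_4$ by the nontrivial alternating bicharacter on the dual of the normal subgroup $(\Z/2)^2$. Dimensions do not change, so the result is Tannakian. Its group has the character table of $\fS_4$, and so is $\fS_4$. The exterior square of the standard representation is now the standard representation. So the resulting autoequivalence exchanges the two three-dimensional irreducibles.} so we may assume that $g$ is a transposition.

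In types $\mathbb{G}_2$, $\mathbb{F}_4$ and $\mathbb{E}_8$, Lemma~\ref{lem:top} and~\eqref{eq:topweight} now show that $\fF_3$, $\fF_4$ and $\fF_5$ are finite dimensional, with top degrees at most $4$, $12$ and $40$. By (N2) these bounds are attained. So $\fN_I\cong\fF_n$.

In type $\mathbb{E}_6$, the three classes of $\fS_3$ have centralizers of different orders, so $E_g$ has label $(g,1)$. Part (1) of Lemma~\ref{lem:two} then shows that the complement of $\C[c]$ in $V$ has underlying representation $\rho$. It is supported either at the identity or on the $3$-cycles. In the second case its braiding is diagonal, with $q_{11}=q_{22}=-\omega$ and $q_{12}q_{21}=\omega^{-2}$ for a primitive cube root of unity $\omega$. This is of affine Cartan type $\mathbb{A}_1^{(1)}$, so its Nichols algebra is infinite dimensional~\cite{Hec}, contrary to Lemma~\ref{lem:top}. Hence $\fB(V)=\fF_3'$. It has top degree $20$ by (N3), and so $\fN_I\cong\fF_3'$.

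\subsection{Formality}
In every row, $\fN_I$ is generated in bidegree $(1,2)$. So $H^\bullet\cE$ is concentrated in the degrees $T^kQ^{-2k}$. On a minimal $A_\infty$-model of $\cE$, the operation $m_j$ has degree $T^{2-j}Q^0$, so it vanishes unless $j=2$. Thus $\cE$ is formal. The module $\Pi(B_p)$ has one-dimensional cohomology for $B_p$ leading, so it corresponds to a simple module.

Modules over $\fN_I$ in $\Rep\cG$ are modules over $\fB\rtimes\cG$, so Proposition~\ref{prop:koszul} gives the ring isomorphism. It also embeds the Verdier quotient fully faithfully in the derived category of $\cE$, with image generated by the simple modules. Adding $\lfloor l/2\rfloor$ to the cohomological degree in $Q$-degree $l$ places $H^\bullet\cE$ in degree zero. This identifies the image with the bounded derived category in the statement, and completes the proof of Theorem~\ref{thm:cusp}.\qed

\begin{remark}
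In type $\mathbb{B}_2$ we have $\mathfrak{u}_2=\C\langle v_1,v_2\rangle/(v_1^2,\,v_2^2,\,(v_1v_2)^2+(v_2v_1)^2)$. Its invariant cohomology gives
\[
H^\bullet\End(\bP_I)\cong\C[x,y,u]/(xy),\qquad\deg x=q,\quad\deg y=q^2,\quad\deg u=q^3t^{-1}.
\]
So the hypothesis of Theorem~\ref{thm:poly} cannot be dropped.
\end{remark}

\section{Further work}
We have not determined the cohomological degrees of the generators in Theorem~\ref{thm:poly}(2). The geometry of Hilbert schemes suggests that a box contributes a generator of degree $q^{\mathrm{leg}+1}t^{-\mathrm{arm}}$. We have also not identified $\fN_I$ for the cuspidal cell of $\mathbb{E}_7$, or for $\mathbb{A}_3\subset\mathbb{H}_4$, although Theorem~\ref{thm:hopf} applies to both. Finally, Theorem~\ref{thm:cusp} turns finite generation of the cohomology of $\fF_4$ and $\fF_5$ into a question about Soergel bimodules.

\end{document}
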